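\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\He}{\mathscr{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[Mod $p$ homology below twice the rank]{Vanishing of mod $p$ homology below twice the rank over rings of $S$-integers with infinitely many units}
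\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\OO$ be the ring of $S$-integers in a number field $k$, and let $G$ be a reductive $k$-group of semisimple $k$-rank $\ell$. We prove that if $\OO^{\times}$ is infinite then, for every prime $p$, no generic system of Hecke eigenvalues occurs in the mod $p$ homology of the $S$-congruence subgroups of $G$ in degrees less than $2\ell$. This doubles the range given by the theory of Borel and Serre. A refinement of the argument proves the vanishing conjecture of Calegari and Geraghty for $\GL_3$ over real quadratic fields, whenever the residual Galois representation stays irreducible over $k(\mu_{p^\infty})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a finite set $S$ of its places that includes the archimedean ones. We write $\OO$ for the ring of $S$-integers and $\A$ for the ring of adeles without the components in $S$. Let $G$ be a connected reductive $k$-group of semisimple $k$-rank $\ell\geq 1$, let $K\subset G(\A)$ be a compact open subgroup, and let $\F$ be an algebraic closure of $\F_p$. Set
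$$
\X=G(\A)/K,\qquad M=\F[\X],\qquad H_i(K)=H_i(G(k),M).
$$
Thus $H_i(K)$ is the sum of the groups $H_i(\Gamma,\F)$ for finitely many $S$-congruence subgroups $\Gamma$, one for each $G(k)$-orbit on $\X$. Choose a finite set $\Sigma$, containing $S$ and the places above $p$, such that $K=K_\Sigma\times\prod_{v\notin\Sigma}K_v$ with $K_v$ hyperspecial. The spherical Hecke algebras $\He_v$ over $\F$, for $v\notin\Sigma$, generate a commutative algebra $\T$ acting on $M$ and on $H_i(K)$. By a \emph{system of eigenvalues} we mean the kernel $\m$ of an $\F$-algebra homomorphism $\T\to\F$.

By the work of A.~Borel and J.-P.~Serre \cite{BS}, the homology in degrees $i<\ell$ is accounted for by the proper parabolic subgroups. For $G=\SL_2$, where $\ell=1$, much more is known when $\OO^\times$ is infinite. The group $\SL_2(\OO)$ is then generated by elementary matrices \cite{Va}, even boundedly \cite{MRS}, and its congruence kernel is finite \cite{Se}, so that the homology in degree one is Eisenstein as well. The aim of this paper is to show that infinitely many units double the Borel--Serre range for \emph{every} $G$.

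To state the result, we fix a unit $u\in\OO^\times$ of infinite order that generates a direct factor of $\OO^\times$. For $v\notin\Sigma$, let $p^{e(v)}$ be the $p$-primary component of the order of $u$ modulo the prime ideal $\p_v$. Given an integer $m\geq1$, we call $v\notin\Sigma$ \emph{$m$-good} if $G$ splits over $k_v$, $v(m)=0$, the ideal $\p_v$ has a generator $\pi\equiv1\pmod{m\OO}$, and $p^{e(v)}\nmid m$. The order $q_v$ of the residue field is then $\equiv 1\pmod p$, and $\m$ has a Satake parameter $s_v\colon X_*(T_v)\to\F^\times$. Here $T_v$ is a split maximal torus over $k_v$, and $s_v$ is defined up to the Weyl group.

Fix also a finite set $\Lambda$ of $k$-cocharacters of $G$ such that every proper Levi $k$-subgroup has a central cocharacter which is $G(k)$-conjugate to a member of $\Lambda$. Let $\Lambda_v\subset X_*(T_v)$ consist of the cocharacters conjugate over $k_v$ to some $\lambda^{\pm1}$ with $\lambda\in\Lambda$. We say that $\m$ is \emph{generic} if for every $m$ there is an $m$-good $v$ such that $s_v(\nu)\neq1$ for all $\nu\in\Lambda_v$.

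\begin{thm}\label{T:Main}
Assume that $\OO^\times$ is infinite. If $\m$ is generic, then $H_i(K)_\m=0$ for all $i<2\ell$.
\end{thm}

There is no restriction on $p$, on the level, or on the signature of $k$. Genericity can be read off from a Galois representation when one is available. For $G=\GL_n$, we say that a continuous representation $\rho\colon\Gal(\bar k/k)\to\GL_n(\F)$ is \emph{attached} to $\m$ if the eigenvalues of $\rho(\Fr_v)$ form the Satake parameter of $\m$ for almost all $v$ with $q_v\equiv1\pmod p$. (The usual normalizations have this property, possibly after passing to the contragredient.)

\begin{cor}\label{C:GLn}
Assume that $\OO^\times$ is infinite, that $G=\GL_n$, and that $\rho$ is attached to $\m$. Suppose that the commutator subgroup of the image of $\rho$ contains a matrix whose eigenvalues $\alpha_1,\ldots,\alpha_n$ satisfy $\prod_{i\in I}\alpha_i\neq1$ for every nonempty proper subset $I\subset\{1,\ldots,n\}$. Then $H_i(K)_\m=0$ for $i<2n-2$. This applies whenever $n\geq3$ and the image of $\rho$ contains $\SL_n(\F_p)$.
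\end{cor}

The problem of locating torsion classes has attracted much attention. For $S$ equal to the set of archimedean places, tempered automorphic representations contribute to the homology only in an explicit interval of degrees $[q_0,q_0+l_0]$; see \cite{BW}. F.~Calegari and D.~Geraghty \cite{CG} conjectured the same for $H_*(K)_\m$ when $\m$ is non-Eisenstein, that is, when its Galois representation is irreducible. This is one of the hypotheses of their extension of the Taylor--Wiles method (see also \cite{KT}). Results of this kind are known for many Shimura varieties; see, for instance, \cite{CS} and \cite{CT}, where the word ``generic'' has a different meaning. The locally symmetric spaces for $\GL_n$ with $n\geq3$, however, are not algebraic varieties. The conjecture is accessible for $\GL_3$ over $\Q$ because there $q_0=\ell$. For $\GL_3$ over a real quadratic field one has $\ell=2$ and $[q_0,q_0+l_0]=[4,7]$, and the conjecture appears as an assumption in the recent work \cite{Ri}.

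Our second theorem treats this case. It uses P.~Scholze's theorem \cite{Sch} that, over a totally real or CM field, every $\m$ occurring in the homology of $\GL_n$ has an attached semisimple representation $\rho_\m$. In this generality Scholze's theorem rests on the endoscopic classification for classical groups. It plays no role in Theorem \ref{T:Main} or Corollary \ref{C:GLn}.

\begin{thm}\label{T:CG}
Let $k$ be a totally real or CM field whose ring of integers $\OO$ has infinitely many units. Let $G=\GL_n$ with $n\geq3$, and let $K$ be neat. Suppose that $\m$ occurs in $H_*(K)$ and that the restriction of $\rho_\m$ to $\Gal(\bar k/k(\mu_{p^\infty}))$ is irreducible. Then $H_i(K)_\m=0$ for $i\leq n$. If $n=3$ and $k$ is real quadratic, then
$$
H_i(K)_\m=0\quad\text{for all}\quad i\notin[q_0,q_0+l_0]=[4,7].
$$
\end{thm}

By Clifford theory, an irreducible three-dimensional representation becomes reducible over $k(\mu_{p^\infty})$ only if it is induced from a cubic subextension of $k(\mu_{p^\infty})/k$. So for $n=3$ and $p\neq3$ our hypothesis is the usual Taylor--Wiles condition of irreducibility over $k(\mu_p)$. For $n=3$ and $p\equiv2\pmod3$ it holds for all non-Eisenstein $\m$.

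The assumption on units cannot be dropped from Corollary \ref{C:GLn}, and the bound $2\ell$ cannot be raised in general; see \S\ref{S:Ex}. On the other hand, our range does not grow with $|S|$, so it stays below the conjectured one for larger $n$ or larger fields.

The proof of Theorem \ref{T:Main} combines three known devices. The first is the tensor square of the Steinberg module, which figures in \cite{GKR}, \cite{MPW} and \cite{MPP}. The second is the choice, by Kummer theory and Chebotarev's theorem, of primes modulo which the order of a unit has a large $p$-part. Here we follow A.~Morgan, A.~Rapinchuk and B.~Sury \cite[\S\S2--3]{MRS}; similar primes occur in the methods of Kolyvagin and of Taylor and Wiles. The third is the fixed-point congruence behind the Brauer homomorphism of D.~Treumann and A.~Venkatesh \cite{TV}. The new step is to apply this congruence to units in the centers of Levi subgroups. It shows that suitable Hecke operators act on the homology of these groups of units as sums of transfers, and those transfers vanish in low degrees.

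The paper is organized as follows. In \S\ref{S:St} we prove a vanishing criterion valid over any field (Proposition \ref{P:St}). In \S\ref{S:NT} we construct the auxiliary primes, study the Hecke operators at them, and prove the key Theorem \ref{T:Key}. Theorem \ref{T:Main} and Corollary \ref{C:GLn} are proved in \S\ref{S:Main}, and Theorem \ref{T:CG} in \S\ref{S:CG}. Finally, \S\ref{S:Ex} contains examples.

\vskip2mm

\noindent{\bf Notations and conventions.} Parabolic and Levi subgroups are defined over $k$, and $G$ counts as a Levi subgroup of itself. We write $P=LN$ for a Levi decomposition. For a Levi subgroup $L$, we let $\ell(L)$ be its semisimple $k$-rank and $Z_L$ its maximal $k$-split central torus, and we set
$$
c(L)=\dim Z_L-\dim Z_G=\ell-\ell(L).
$$
The stabilizer of a point $x$ in a group $A$ is denoted $A_x$. Elements of a permutation module are viewed as finitely supported functions, and tensor products of modules are taken over $\F$. The \emph{$p$-rank} of a finite abelian group $B$ is $\dim_{\F_p}B/pB$; it does not increase on passing to subgroups or quotients. Standard facts about group homology can be found in \cite{Br}.

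\section{Steinberg modules and transfers}\label{S:St}

In this section the field $k$ is arbitrary. Let $L$ be a Levi subgroup with $d=\ell(L)\geq1$. By the Solomon--Tits theorem, the chain complex of its Tits building gives an exact sequence of $\F[L(k)]$-modules
\begin{equation}\label{E:ST}
0\to\St_L\to C_{d-1}\to\cdots\to C_0\to\F\to0,
\end{equation}
which defines the Steinberg module $\St_L$. Here $C_i$ is the sum of the modules $\F[L(k)/P(k)]$ over the standard parabolic subgroups $P=L'N'$ of $L$ with $\ell(L')=d-1-i$. For $d=0$ we set $\St_L=\F$. In all cases $Z_L(k)$ acts trivially on $\St_L$. Our goal is the following criterion.

\begin{prop}\label{P:St}
Let $V$ be an $\F[G(k)]$-module such that
$$
H_j(L(k),\St_L\otimes\St_L\otimes V)=0
$$
for every proper Levi subgroup $L$ and every $j<c(L)$. Then
$$
H_j(G(k),\St_G\otimes V)=0\quad\text{for}\quad j<\ell.
$$
If in addition $H_*(P(k),V)=0$ for all proper parabolic subgroups $P$, then $H_i(G(k),V)=0$ for $i<2\ell$.
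\end{prop}

\begin{proof}
We use a theorem of M.~Reeder \cite[Proposition 1.1]{Re} (see also \cite[Theorem 2.1]{APS}): for a parabolic subgroup $P=L'N'$ of $L$, there is an $L'(k)$-embedding $\St_{L'}\to\St_L$ that induces an isomorphism of $P(k)$-modules $\mathrm{Ind}_{L'(k)}^{P(k)}\St_{L'}\simeq\St_L$. Two applications of Shapiro's lemma then give
\begin{equation}\label{E:Reeder}
H_j(L(k),C_i\otimes\St_L\otimes V)\simeq\bigoplus_{L'}H_j(L'(k),\St_{L'}\otimes V),
\end{equation}
where $L'$ runs over the standard Levi subgroups of $L$ with $\ell(L')=d-1-i$.

We show by induction on $d=\ell(L)$ that $H_j(L(k),\St_L\otimes V)=0$ for all Levi subgroups $L$ and all $j<\ell$. For $d=0$ this is the hypothesis, since $c(L)=\ell$. For $d\geq1$, tensor (\ref{E:ST}) with $\St_L\otimes V$. By (\ref{E:Reeder}) and the induction hypothesis, the $d$ middle terms have no homology in degrees $<\ell$. So for $j<\ell$ the connecting homomorphisms give an injection
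$$
H_j(L(k),\St_L\otimes V)\hookrightarrow H_{j-d}(L(k),\St_L\otimes\St_L\otimes V).
$$
The target vanishes because $j-d<c(L)$; for $L=G$ this degree is negative. This proves the first assertion. Under the additional hypothesis, the sequence (\ref{E:ST}) for $G$, tensored with $V$, yields $H_i(G(k),V)\simeq H_{i-\ell}(G(k),\St_G\otimes V)$, and the second assertion follows.
\end{proof}

The hypothesis of the proposition will be checked by means of transfers. Let $A'$ be a subgroup of finite index in a group $A$. Recall that the transfer $H_j(A,\F)\to H_j(A',\F)=H_j(A,\F[A/A'])$ is induced by the map sending $1$ to the sum of all cosets. Hence, if $f$ is an $A$-invariant element of a permutation module, the map on homology induced by $1\mapsto f$ is a linear combination of the transfers to the subgroups $A_y$, with one $y$ from each orbit in the support of $f$.

\begin{lem}\label{L:Tr}
If $A$ is free abelian of finite rank and $A/A'$ has $p$-rank greater than $j$, then the transfer $H_j(A,\F)\to H_j(A',\F)$ is zero.
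\end{lem}

\begin{proof}
Choose a basis $a_1,\ldots,a_r$ of $A$ such that $d_1a_1,\ldots,d_ra_r$ is a basis of $A'$. For an infinite cyclic group, the transfer is multiplication by the index in degree $0$, and sends a generator to a generator in degree $1$. By the K\"unneth formula, the transfer takes $\bigwedge_{i\in I}a_i$ to $\prod_{i\notin I}d_i$ times the corresponding basis vector of $H_{|I|}(A',\F)$. More than $j$ of the $d_i$ are divisible by $p$, so this coefficient is zero when $|I|=j$.
\end{proof}

\section{Results on primes and Hecke operators}\label{S:NT}

\noindent{\bf 1. Primes at which the unit has large order.} We return to the notations of \S1. All our auxiliary primes come from the next lemma.

\begin{lem}\label{L:Cheb}
Let $E/k$ be a finite Galois extension, let $\sigma\in\Gal(\bar k/k(\mu_{p^\infty}))$, and let $e\geq1$. There are infinitely many $v\notin\Sigma$, unramified in $E$, such that $\Fr_v$ is conjugate to $\sigma|E$ and $e(v)\geq e$.
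\end{lem}

\begin{proof}
Let $\mu$ be the number of roots of unity in $k$. By its choice, $u$ is not the product of a root of unity and a $p$-th power in $k$. So by \cite[Proposition 2.1]{MRS}, a $p^a$-th root $\theta$ of $u$ has degree $p^a$ over $k$, and $[k(\theta)\cap k^{\mathrm{ab}}:k]\leq\mu$. Thus $[k^{\mathrm{ab}}(\theta):k^{\mathrm{ab}}]\geq p^a/\mu$, and we can fix $a$ so that $\theta\notin Ek^{\mathrm{ab}}$. Multiplying $\sigma$ by an element of $\Gal(\bar k/Ek^{\mathrm{ab}})$ if necessary, we may assume that $\sigma(\theta)\neq\theta$. Then $\sigma$ moves every $p^a$-th root of $u$.

Apply Chebotarev's theorem to the restriction of $\sigma$ to $E(\mu_{p^{a+e}},\theta)$. For the resulting places $v\notin\Sigma$, the number $q_v-1$ is divisible by $p^{a+e}$, while $u$ is not a $p^a$-th power in $k_v$. By Hensel's lemma it is not a $p^a$-th power modulo $\p_v$ either. Since $(\OO/\p_v)^\times$ is cyclic, $e(v)\geq e$.
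\end{proof}

\noindent{\bf 2. Constant terms.} Let $v\notin\Sigma$ be such that $G$ splits over $k_v$ and $q_v\equiv1\pmod p$. Set $\X_v=G(k_v)/K_v$ and $M_v=\F[\X_v]$, so that $\He_v=\mathrm{End}_{G(k_v)}(M_v)$. For a parabolic subgroup $P=LN$, summation over the $N(k_v)$-orbits defines the \emph{constant term}
$$
M_v\to\F[N(k_v)\backslash\X_v],\qquad f\mapsto f_P.
$$
By the Iwasawa decomposition, $L(k_v)$ is transitive on $N(k_v)\backslash\X_v$, with hyperspecial stabilizers. So each $t\in\He_v$ induces an element $t_P$ of the spherical Hecke algebra of $L(k_v)$, and $(tf)_P=t_Pf_P$. In the Satake isomorphism \cite{Gr} we may specialize $q_v^{1/2}$ to $1\in\F$. The map $t\mapsto t_P$ then becomes the inclusion
$$
\F[X_*(T_v)]^{W}\subset\F[X_*(T_v)]^{W_L},
$$
where $T_v\subset L$, and $W$ and $W_L$ are the Weyl groups. Since $\Lambda_v$ is $W$-stable, the polynomial
$$
\Phi_v(\xi)=\prod_{\nu\in\Lambda_v}(\xi-[\nu])
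$$
has coefficients in $\He_v$. The image of $\Phi_v(1)$ in $\T/\m=\F$ is $\prod_\nu(1-s_v(\nu))$.

\begin{lem}\label{L:Phi}
Let $\lambda$ be a central cocharacter of $L$ conjugate to a member of $\Lambda$, and let $\pi$ be a uniformizer at $v$. Then $\Phi_v(\lambda(\pi))$ annihilates $\F[N(k_v)\backslash\X_v]$.
\end{lem}

\begin{proof}
The central element $\lambda(\pi)$ acts as the Hecke operator of $L(k_v)$ with Satake transform $[\lambda]$ (or its inverse, depending on conventions). This is a root of $\Phi_v$.
\end{proof}

Now let $Z\subset G$ be a $k$-split torus. We write $Z(\OO_v)$ for the maximal compact subgroup of $Z(k_v)$, and $C$ for its Sylow $p$-subgroup, which is finite. For $y\in\X_v$, let $\Psi(y)$ be the set of weights of $Z$ in $\Lie G$ that are trivial on $C_y$.

\begin{lem}\label{L:Fix}
{\rm(a)} If $\nu\in X_*(Z)$ and $\nu(u)$ fixes $y$, then $p^{e(v)}$ divides $\langle\beta,\nu\rangle$ for all $\beta\in\Psi(y)$.

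{\rm(b)} Let $P=LN$ be a parabolic subgroup with $Z\subset L$, and let $f\in M_v$ be $C$-invariant with $f_P=0$. Then for every $y$ in the support of $f$, the set $\Psi(y)$ contains a weight of $Z$ in $\Lie N$.
\end{lem}

\begin{proof}
(a): The stabilizer of $y$ is a closed subgroup of the abelian profinite group $Z(\OO_v)$. It therefore contains the $p$-component of $\nu(u)$, which thus lies in $C_y$. So $\beta(\nu(u))=u^{\langle\beta,\nu\rangle}$ has trivial $p$-component in $\OO_v^\times$, as required.

(b): Suppose that $\Psi(y)$ contains no weight of $Z$ in $\Lie N$. Then $C_y$ fixes no nonzero vector of $\Lie N$, and hence centralizes no nontrivial element of $N(k_v)$. We claim that $y$ is the only fixed point of $C_y$ in $N(k_v)y$. Indeed, if $gy$ is fixed, with $g\in N(k_v)$, then $h\mapsto g^{-1}hgh^{-1}$ is a cocycle of $C_y$ with values in $N(k_v)_y$. The latter is a nilpotent profinite group of order prime to $p$, so the cocycle is a coboundary. This means that the coset $gN(k_v)_y$ contains an element centralized by $C_y$, whence $gy=y$.

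All other $C_y$-orbits in $N(k_v)y$ thus have length divisible by $p$. Since $f$ is constant on each of them, $f(y)=f_P(N(k_v)y)=0$.
\end{proof}

\noindent{\bf 3. Key statement.} Let $L$ be a proper Levi subgroup, and set $Z=Z_L$. The commutative algebra $R=\T[Z(k)]$ acts on $M$ by $L(k)$-endomorphisms. Let $\M$ be its maximal ideal generated by $\m$ and the elements $z-1$, $z\in Z(k)$. A central element of a group acts trivially on its homology with any coefficients. So if $V$ is an $R$-module with a commuting action of $L(k)$, and the two actions of $Z(k)$ agree, then
\begin{equation}\label{E:Loc}
H_*(L(k),V)_\m=H_*(L(k),V_\M).
\end{equation}

For $m\geq1$, let $Z[m]$ be the principal congruence subgroup of level $m$ in $\prod_{w\notin S}Z(\OO_w)$. Every $x\in\X$ is fixed by some $Z[m]$. Suppose that this is so, that $v$ is $m$-good, and that $\pi\equiv 1\pmod{m\OO}$ generates $\p_v$. Write $x=(x^v,x_v)$ with $x_v\in\X_v$. Then
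\begin{equation}\label{E:Stab}
Z(\OO_v)\ \text{fixes}\ x_v,\qquad\text{and}\qquad\nu(\pi)\ \text{fixes}\ x^v\ \text{for all}\ \nu\in X_*(Z).
\end{equation}

\begin{thm}\label{T:Key}
Let $\m$ be generic, and let $D$ be an $\F[L(k)]$-module on which $Z(k)$ acts trivially. Then $H_j(L(k),D\otimes M)_\m=0$ for $j<c(L)$.
\end{thm}

\begin{proof}
Put $c=c(L)$. We identify $X_*(Z)$ with the central subgroup
$$
A=\{\nu(u)\mid\nu\in X_*(Z)\}
$$
of $L(k)$. By (\ref{E:Loc}) and the Hochschild--Serre spectral sequence for $A\subset L(k)$, it suffices to prove that $H_j(A,M)_\M=0$ for $j<c$. The group $H_j(A,M)$ is spanned by the images of the groups $H_j(A_x,\F)$, $x\in\X$. We fix $x$ and construct an element $t\in R\setminus\M$ that annihilates this image.

The subgroup $A_x$ has finite index in $A$. So we can choose $m$ such that $Z[m]$ fixes $x$, and such that for any $c$ linearly independent weights $\beta_1,\ldots,\beta_c$ of $Z$ in $\Lie G$,
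\begin{equation}\label{E:Lat}
\{(\langle\beta_1,\nu\rangle,\ldots,\langle\beta_c,\nu\rangle)\mid\nu\in A_x\}\supset m\Z^c.
\end{equation}
Since $\m$ is generic, there is an $m$-good $v$ with $\Phi_v(1)\notin\m$. Let $\pi$ be as in (\ref{E:Stab}). There are finitely many proper Levi subgroups $L'\supset L$. For each of them pick $\lambda_{L'}\in X_*(Z_{L'})\subset X_*(Z)$ conjugate to a member of $\Lambda$, and set
$$
t=\prod_{L'}\Phi_v(\lambda_{L'}(\pi))\in R.
$$
Modulo $\M$ this is a power of $\Phi_v(1)$, so $t\notin\M$. By (\ref{E:Stab}) we have $tx=x^v\otimes f$, where $f\in M_v$ is $Z(\OO_v)$-invariant. By Lemma \ref{L:Phi},
\begin{equation}\label{E:Cusp}
f_{P'}=0\quad\text{for every proper parabolic subgroup}\ P'=L'N'\ \text{with}\ L'\supset L.
\end{equation}

Let $y$ be in the support of $f$. We claim that $\Psi(y)$ contains $c$ linearly independent weights. Otherwise the identity component $Z'$ of the common kernel of the weights in $\Psi(y)$ has dimension greater than $\dim Z_G$. Its centralizer $L'$ is then a Levi factor of a proper parabolic subgroup $P'=L'N'$, and $L'\supset L$. All weights of $Z$ in $\Lie N'$ are nontrivial on $Z'$, so none of them lies in $\Psi(y)$. In view of (\ref{E:Cusp}), this contradicts Lemma \ref{L:Fix}(b).

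Take independent $\beta_1,\ldots,\beta_c\in\Psi(y)$, and let $A'$ be the stabilizer of $y$ in $A_x$. By Lemma \ref{L:Fix}(a), these weights define a homomorphism
$$
A_x/A'\to(\Z/p^{e(v)}\Z)^c.
$$
By (\ref{E:Lat}) its image contains $m(\Z/p^{e(v)}\Z)^c$, which has $p$-rank $c$ because $p^{e(v)}\nmid m$. So $A_x/A'$ has $p$-rank at least $c$.

Finally, the composition of $H_j(A_x,\F)\to H_j(A,M)$ with $t$ is induced by the map $1\mapsto x^v\otimes f$. It is therefore a linear combination of transfers to subgroups $A'$ of the above kind. For $j<c$ they all vanish by Lemma \ref{L:Tr}.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

We still have to dispose of the parabolic subgroups. When Galois representations are available, this is the familiar fact that the homology of the boundary is Eisenstein. We give a direct argument.

\begin{lem}\label{L:Par}
If $\m$ is generic, then $H_*(P(k),M)_\m=0$ for every proper parabolic subgroup $P=LN$.
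\end{lem}

\begin{proof}
We keep the notations $Z$, $R$ and $\M$ of \S3.3. By (\ref{E:Loc}) and the Hochschild--Serre spectral sequence for $N(k)\subset P(k)$, it suffices to show that $H_b(N(k),M)_\M=0$ for all $b$. As before, we fix $x\in\X$ and find an element of $R\setminus\M$ that annihilates the image of $H_b(N(k)_x,\F)$.

Let $N=N_0\supset N_1\supset\cdots$ be the lower central series, with vector group quotients $V_i=N_i/N_{i+1}$. The image $U_i$ of $N_i(\A)_x$ in $V_i(\A)$ is compact and open, so $U_i/pU_i$ is finite. Choose $m$ such that $Z[m]$ fixes $x$ and acts trivially on all the groups $U_i/pU_i$. Take an $m$-good $v$ with $\Phi_v(1)\notin\m$. Put $z=\lambda(\pi)$, where $\pi$ is as in (\ref{E:Stab}) and $\lambda\in X_*(Z)$ is conjugate to a member of $\Lambda$.

Let $\Delta$ be the stabilizer of $x^v$ in $N(k)$. It is normalized by $z$. The classes in question come from $H_b(\Delta,M_v)$ under the map induced by $f\mapsto x^v\otimes f$, and this map commutes with $z$ and with $\He_v$. As $\Phi_v(z)\notin\M$, it is enough to show that $\Phi_v(z)$ is nilpotent on $H_b(\Delta,M_v)$.

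By strong approximation for unipotent groups, $\Delta$ is dense in $N(k_v)$, and the successive quotients of the series $\Delta\cap N_i(k)$ are the groups $\Delta_i=V_i(k)\cap U_i^v$, where $U_i^v$ is the component of $U_i$ away from $v$. In particular, $\Delta$ and $N(k_v)$ have the same orbits on $\X_v$. For $y\in\X_v$, the corresponding quotients for $\Delta_y$ are subgroups $\Delta_{y,i}\subset\Delta_i$, and $\Delta_i/\Delta_{y,i}$ is a torsion group without $p$-torsion. Now $H_*(B,\F)=\bigwedge^*(B\otimes_\Z\F)$ for every torsion-free abelian group $B$. Hence the inclusions $\Delta_{y,i}\subset\Delta_i$ induce isomorphisms on homology with coefficients in $\F$. Comparing the spectral sequences of the successive central extensions, we see that $\Delta_y\subset\Delta$ does so too. By Shapiro's lemma, the constant term therefore gives an isomorphism
\begin{equation}\label{E:Tens}
H_b(\Delta,M_v)\simeq H_b(\Delta,\F)\otimes\F[N(k_v)\backslash\X_v].
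\end{equation}
Here $z$ acts diagonally, and $\He_v$ acts on the second factor.

The group $\Delta_i/p\Delta_i$ embeds in $U_i^v/pU_i^v$, so $z$ acts trivially on it by the choice of $m$. The same spectral sequences show that $z$ is unipotent on $H_b(\Delta,\F)$. Thus on (\ref{E:Tens}) the operator $z$ differs from $1\otimes z$ by a nilpotent operator that commutes with $1\otimes z$ and with $\He_v$. Since $\Phi_v(1\otimes z)=0$ by Lemma \ref{L:Phi}, the operator $\Phi_v(z)$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
Localization commutes with group homology. Theorem \ref{T:Key} with $D=\St_L\otimes\St_L$, together with Lemma \ref{L:Par}, shows that $V=M_\m$ satisfies all the hypotheses of Proposition \ref{P:St}. Hence $H_i(K)_\m=H_i(G(k),M_\m)=0$ for $i<2\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:GLn}]
Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard cocharacters of the diagonal torus, and take $\Lambda=\{\varepsilon_1+\cdots+\varepsilon_a\mid 0<a<n\}$. Then $\Lambda_v$ consists of the cocharacters $\pm\sum_{i\in I}\varepsilon_i$, with $I$ nonempty and proper. The given matrix has the form $\rho(\sigma)$ with $\sigma\in\Gal(\bar k/k^{\mathrm{ab}})$. Given $m$, let $E$ be the compositum of the field cut out by $\rho$ and the ray class field of $k$ modulo $m$, and choose $e$ with $p^e\nmid m$. The places $v$ provided by Lemma \ref{L:Cheb} split completely in the ray class field. So almost all of them are $m$-good, with Satake parameter $(\alpha_1,\ldots,\alpha_n)$. Thus $\m$ is generic, and Theorem \ref{T:Main} applies with $\ell=n-1$.

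For $n\geq3$ the group $\SL_n(\F_p)$ is perfect, so it remains to find a suitable matrix in it. Let $\alpha\in\F_{p^n}^\times$ have order $1+p+\cdots+p^{n-1}$. Multiplication by $\alpha$ on $\F_{p^n}$ has determinant $1$ and eigenvalues $\alpha,\alpha^p,\ldots,\alpha^{p^{n-1}}$. A nonempty proper subproduct is a power of $\alpha$ whose exponent is positive and smaller than the order of $\alpha$, so it is not $1$.
\end{proof}

\begin{rem}
Theorem \ref{T:Main} also holds with coefficients in the local system defined by a smooth finite-dimensional $\F$-representation of $K_\Sigma$. Indeed, it suffices to apply the Hochschild--Serre spectral sequence to the kernel of this representation.
\end{rem}

\section{Proof of Theorem \ref{T:CG}}\label{S:CG}

In this section $k$, $G$, $K$ and $\m$ are as in Theorem \ref{T:CG}. Since $\m$ need not be generic, we will use Galois representations for Levi subgroups in place of the polynomials $\Phi_v$.

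Let $T$ be the diagonal torus, and identify $X_*(T)$ with $A=\{\nu(u)\mid\nu\in X_*(T)\}$. For a Levi subgroup $L\supset T$, set
$$
h_j(L)=H_j(L(k),\St_L\otimes M).
$$
The fundamental class $[T]\in\St_L$ of the apartment of $T$ is fixed by $T(k)$ and generates $\St_L$ as an $L(k)$-module. Reeder's embeddings $\St_{L'}\to\St_L$ send $[T]$ to $\pm[T]$. So $f\mapsto[T]\otimes f$ defines maps
$$
\theta_L\colon H_1(A,M)\to h_1(L),
$$
which are compatible, up to sign, with the maps $h_1(L')\to h_1(L)$.

We call a point $x\in\X$ \emph{$e$-deep along a root $\beta$} if $p^e$ divides $\langle\beta,\nu\rangle$ for all $\nu\in A_x$. The argument with (\ref{E:Lat}) shows that, for a fixed $x$, all sufficiently large $e$ have the following property.

\vskip1mm

\noindent$(*)$ \emph{If $A_{x'}\subset A_x$ and $x'$ is $e$-deep along $d$ linearly independent roots, then $A_x/A_{x'}$ has $p$-rank at least $d$.}

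\begin{lem}\label{L:Split}
Let $L\supset T$ be a Levi subgroup with $\ell(L)\leq1$. Let $x\in\X$, $j\geq0$ and $e\geq1$, and set $M(x)=\F[L(\A)x]\subset M$. There is $t\in\T\setminus\m$ whose restriction to $M(x)$ is the sum of $L(\A)$-homomorphisms $t'\colon M(x)\to M(x)$ and $\delta\colon M(x)\to M$ such that

{\rm(1)} $t'$ induces zero on $H_j(L(k),\St_L\otimes M(x))$;

{\rm(2)} every $x'$ in the support of $\delta(x)$ satisfies $A_{x'}\subset A_x$, and is $e$-deep along a root that is not a root of $L$.
\end{lem}

\begin{proof}
For almost all $v$ the stabilizer of $x_v$ is $\GL_n(\OO_v)$, and the spherical Hecke algebra of $L(k_v)$ acts on $M(x)$. We consider only such $v$.

The space $H=H_j(L(k),\St_L\otimes M(x))$ is finite-dimensional, and each system of eigenvalues in it has an attached Galois representation with values in $L(\F)$. To see this, we may shrink the level $L(\A)_x$ to a neat product subgroup, by the Hochschild--Serre spectral sequence. By \cite{BS}, the space $H$ is then a Borel--Moore homology group of a product of locally symmetric spaces for $\GL_1$ and $\GL_2$, which are orientable if the level is small enough. The assertion now follows from Poincar\'e duality, the K\"unneth formula, class field theory and \cite{Sch}. Let $\rho_1,\ldots,\rho_s$ be these representations, one for each system. They are reducible, because $L\neq G$.

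By the Brauer--Nesbitt theorem, for each $i$ there is $\sigma_i\in\Gal(\bar k/k(\mu_{p^\infty}))$ such that $\rho_i(\sigma_i)$ and $\rho_\m(\sigma_i)$ have different characteristic polynomials. Lemma \ref{L:Cheb} gives distinct places $v_1,\ldots,v_s$ with $e(v_i)\geq e$ such that the Satake parameters at $v_i$ of $\m$ and of the $i$-th system are not permutations of each other. Fix a parabolic subgroup $P=LN$. We can then choose $t_i\in\He_{v_i}\setminus\m$ such that $(t_i)_P$ has eigenvalue $0$ in the $i$-th system. After replacing $t_i$ by a power, we may assume that $(t_i)_P$ annihilates the corresponding generalized eigenspace. Put
$$
t=\prod_it_i,\qquad t'=\prod_i(t_i)_P,\qquad\delta=t-t'.
$$
Then (1) holds.

For $v=v_i$, the orbit $L(k_v)x_v$ maps bijectively onto $N(k_v)\backslash\X_v$. So the $T(\OO_v)$-invariant functions $f_i=t_ix_v$ and $f_i'=(t_i)_Px_v$ have the same constant term along $P$. A point $x'$ in the support of $\delta(x)$ agrees with $x$ away from the $v_i$, which gives $A_{x'}\subset A_x$. At the places $v_i$ it lies in the support of $\bigotimes f_i-\bigotimes f_i'$. Hence for some $i$ its $v_i$-component is in the support of $f_i-f_i'$. By Lemma \ref{L:Fix} with $Z=T$, the point $x'$ is $e$-deep along a root of $T$ in $\Lie N$. This proves (2).
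\end{proof}

\begin{lem}\label{L:Onto}
For every Levi subgroup $L\supset T$ we have $h_0(L)_\m=0$, and $\theta_L$ becomes surjective after localization at $\m$.
\end{lem}

\begin{proof}
Given $x\in\X$, apply Lemma \ref{L:Split} to $T$, with $j=0$ and $e$ as in $(*)$. In $h_0(T)$ the class of $tx$ equals that of $\delta(x)$. The latter is zero, since $\delta(x)$ is $A_x$-invariant and all $A_x$-orbits in its support have length divisible by $p$. So $h_0(T)_\m=0$. As $[T]$ generates $\St_L$, the group $h_0(L)$ is a quotient of $h_0(T)$, and the first assertion follows.

For the second, suppose first that $\ell(L)\leq1$, and put $B=A\cap Z_L(k)$. The group $h_1(L)$ is spanned by classes $\gamma\in H_1(L(k),\St_L\otimes M(x))$ for various $x$. Apply Lemma \ref{L:Split} with $j=1$, taking $e$ so large that no root outside $L$ vanishes modulo $p^e$ on $B_x$. Then $t\gamma=\delta_*\gamma$. All $B_x$-orbits in the support of $\delta(x)$ have length divisible by $p$, so $\delta(x)$ maps to zero in the coinvariants $M_B$. Since $B$ is central in $L(\A)$, the composition of $\delta$ with $M\to M_B$ is zero. The exact sequence
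$$
\St_L\otimes H_1(B,M)\to h_1(L)\to H_1(L(k)/B,\St_L\otimes M_B)
$$
now shows that $t\gamma$ is in the image of the first map. That map is $L(k)$-invariant, so its image equals the image of $[T]\otimes H_1(B,M)$, which is contained in the image of $\theta_L$.

If $\ell(L)\geq2$, tensor (\ref{E:ST}) with $\St_L\otimes M_\m$. By (\ref{E:Reeder}) and the first assertion, the term coming from $C_1$ has zero coinvariants. The same is then true of its image in the term coming from $C_0$. Hence $h_1(L)_\m$ is spanned by the images of the groups $h_1(L')_\m$, where $L'$ runs over the maximal standard Levi subgroups of $L$. We conclude by induction on $\ell(L)$.
\end{proof}

\begin{lem}\label{L:Zero}
The map $\theta_G$ becomes zero after localization at $\m$.
\end{lem}

\begin{proof}
For $x\in\X$ and $\alpha\in H_1(A_x,\F)$, let $[\alpha,x]$ denote the corresponding class in $h_1(G)$. These classes span the image of $\theta_G$. Each of them comes from $H_1(L(k),\St_L\otimes M(x))$, for any Levi subgroup $L\supset T$. So in the notations of Lemma \ref{L:Split} with $j=1$, the class $t[\alpha,x]$ is the image of $\alpha$ under the map induced by $1\mapsto[T]\otimes\delta(x)$. In other words,
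\begin{equation}\label{E:Step}
t[\alpha,x]=\sum_{x'}a_{x'}[\alpha_{x'},x'],\qquad a_{x'}\in\F.
\end{equation}
Here $x'$ runs over representatives of the $A_x$-orbits in the support of $\delta(x)$, and $\alpha_{x'}$ is the transfer of $\alpha$ to $A_{x'}$.

Fix $x$ and $\alpha$, and take $e$ as in $(*)$. First use (\ref{E:Step}) with $L=T$. Each resulting point $x'$ is $e$-deep along some root $\beta$. Next use (\ref{E:Step}) for $[\alpha_{x'},x']$, with the same $e$ and with the Levi subgroup whose roots are $\pm\beta$. Each resulting point $x''$ is $e$-deep along a root different from $\pm\beta$. It is also $e$-deep along $\beta$, because $A_{x''}\subset A_{x'}$. By $(*)$, the group $A_x/A_{x''}$ has $p$-rank at least $2$, so the transfer of $\alpha$ to $A_{x''}$ is zero by Lemma \ref{L:Tr}. As transfers are transitive, each class $[\alpha_{x'},x']$ is annihilated by an element of $\T\setminus\m$. The same therefore holds for $[\alpha,x]$.
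\end{proof}

\begin{proof}[Proof of Theorem \ref{T:CG}]
Lemmas \ref{L:Onto} and \ref{L:Zero} give $h_0(G)_\m=h_1(G)_\m=0$. Let $Y_K$ be the locally symmetric manifold of level $K$, so that $H_i(K)=H_i(Y_K,\F)$. By \cite{BS}, the homology in degree $i$ of its compactification relative to the boundary is $h_{i-n+1}(G)$. Since $\rho_\m$ is irreducible, the homology of the boundary vanishes after localization at $\m$ \cite[Theorem 4.2]{NT}. Hence
$$
H_i(K)_\m\simeq h_{i-n+1}(G)_\m=0\quad\text{for}\quad i\leq n.
$$

Now let $n=3$ and let $k$ be real quadratic. Then $Y_K$ is orientable of dimension $11$. By Poincar\'e duality and the same result on the boundary, $H_i(K)_\m$ is dual to $H_{11-i}(K)_{\m^\vee}$, where $\m^\vee$ is obtained from $\m$ by the involution $[K_vgK_v]\mapsto[K_vg^{-1}K_v]$. The representation $\rho_{\m^\vee}$ is a cyclotomic twist of the contragredient of $\rho_\m$, so it satisfies the hypothesis of the theorem as well. Therefore $H_i(K)_\m=0$ also for $i\geq8$.
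\end{proof}

\section{Examples}\label{S:Ex}

Let $\mathscr{E}$ be an elliptic curve over $\Q$ without complex multiplication, and let $k$ be $\Q$ or a quadratic field. We take $S$ to be the set of archimedean places. By Serre's open image theorem, for large $p$ the representation $\rho$ of $\Gal(\bar k/k)$ on $\mathscr{E}[p]$ has image $\GL_2(\F_p)$. It then satisfies the eigenvalue condition of Corollary \ref{C:GLn}, as the matrix $-1$ shows. By modularity and quadratic base change, $\mathscr{E}$ gives a cuspidal representation $\Pi$ of $\GL_2$ over $k$ that contributes to the homology with trivial coefficients.

If $k$ is $\Q$ or imaginary quadratic, then $\Pi$ contributes in degree $1$. So the conclusion of Corollary \ref{C:GLn} fails for $n=2$ over every ring of $S$-integers with finitely many units.

If $k$ is real quadratic, then $\Pi$ contributes in degree $2=2\ell$, so the bound in Theorem \ref{T:Main} is attained. Furthermore, the symmetric square of $\Pi$ contributes to the homology of $\GL_3$ in all degrees from $4$ to $7$, and for large $p$ the representation $\mathrm{Sym}^2\rho$ stays irreducible over $k(\mu_{p^\infty})$. Thus the interval in Theorem \ref{T:CG} cannot be shortened. Every element of the commutator subgroup of the image of $\mathrm{Sym}^2\rho$ has the eigenvalue $1$, so this system is covered by Theorem \ref{T:CG} but not by Corollary \ref{C:GLn}.

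\end{document}
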